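\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,fancybox}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\KL}{\mathrm{KL}}
\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator{\dist}{dist}

\title{Black-Box Algorithms for Nonsmooth Convex Problems\\ with Arbitrary Unknown Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much a first-order method can lose by not knowing the structure of a nonsmooth convex objective. Let $h$ be \emph{any} convex function. Let $W$ be the number of products with $A$ and $A^\top$ that the best randomized algorithm with complete knowledge of $h$ needs to minimize $h(Ax+b)$ over a ball to accuracy $\ep$. We give a single deterministic method, which sees only values and subgradients and knows nothing about $h$, that finds and certifies an $\ep$-solution with $O(W^3+W\log(1/\ep))$ oracle calls. The exponent $3$ cannot be lowered, and the second term cannot be removed. A polynomial relation also holds over every compact convex feasible set. Under quadratic growth, linear convergence transfers from the informed algorithm to the black box in the same way. The proofs show that one geometric quantity, the radius of the largest disc of small codimension inside a sublevel set, governs the complexity in both models.
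\end{abstract}

\section{Introduction}

Fast methods for nonsmooth convex optimization rely on structure. With only a Lipschitz constant to work with, the problem
\begin{equation}\label{eq:prob}
f^*:=\min_{x\in X}f(x)
\end{equation}
takes order $1/\ep^2$ subgradient evaluations in high dimension \cite{NY}. The usual remedy is to open the black box. One writes
\begin{equation}\label{eq:comp}
f(x)=h(Ax+b),\qquad \|A\|\le1,
\end{equation}
where the convex function $h$ is known explicitly and the data matrix $A$ is accessed through matrix--vector products. One then designs an algorithm around $h$.

Zhang and Sra \cite{ZS} showed that the box need not always be opened. If $f$ has quadratic growth and consists of $k$ smooth pieces, the bundle-level method converges linearly without being told where the pieces are. Finitely many pieces are only one kind of structure, however. Think of a maximum eigenvalue function on small matrices, or of a sum $\sum_i 2^{-i}|u_i|$ with exponentially many pieces. One can hope to treat such examples one by one, but the question behind all of them is the following.
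\[
\ovalbox{\begin{minipage}{0.8\textwidth}\centering\itshape
Is there one black-box method that profits from every structure from which a fully informed first-order method could profit?
\end{minipage}}
\]
We prove that there is, at a cubic price, and that this price is unavoidable.

\subsection{Overview of Existing Approaches}

Methods of the first kind are given the structure. Smoothing \cite{Nes05} and mirror-prox \cite{Nem04} solve \eqref{eq:comp} with $O(1/\ep)$ products for Lipschitz $h$. Special choices of $h$ allow much more. For $h(u)=\max_iu_i$, the deterministic complexity was recently shown to be $\ep^{-2/3}$ up to logarithms \cite{KOS,KS}.

Methods of the second kind adapt to one prescribed type of hidden structure. Universal methods adapt to H\"older smoothness \cite{Lan,Nes15}. For $k$ unknown $L$-smooth pieces and growth modulus $\mu$, the bound $O(k^2(L/\mu)\log(1/\ep))$ of \cite{ZS} was improved to $O(k\sqrt{L/\mu}\log(1/\ep))$ by Lin and Zhang \cite{LZ1,LZ2}. Fast local rates are known near minimizers with smooth substructure \cite{MS,HL,DJ}, and Gladin \cite{Gla} adapts to subgradients with low-dimensional structure. Each result needs its own hypothesis. To our knowledge, no earlier result compares the two kinds of methods for all convex $h$.

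\subsection{Main Contributions}

We measure structure by the \emph{inner radius} $\varrho_r$. This is the radius of the largest disc of codimension $r$, centered at a minimizer, on which $f\le f^*+\ep$. Below, $R$ is the radius of the feasible set and $M$ is a Lipschitz constant.

\paragraph{i). Ignorance Costs at Most a Cube.}
Let $W$ be the optimal number of products for minimizing \eqref{eq:comp} over a ball when $h$ is known. For every convex $h$, one fixed black-box method needs only
\begin{equation}\label{eq:main}
O\bigl(W^3+W\log(2+MR/\ep)\bigr)
\end{equation}
oracle calls, with a universal constant (Theorem~\ref{thm:main}). Both terms are necessary, the first up to logarithmic factors. Over an arbitrary compact convex set, we obtain the exponent $4$ up to a logarithm.

\paragraph{ii). Universal Methods with a Certificate.}
The method behind \eqref{eq:main} needs $O(1+R^2/\varrho_r^2+r\log(2+MR/\ep))$ calls, simultaneously for all $r$. Its only inputs are $X$ and $\ep$, and it stops with a verifiable certificate. A much simpler method, with one rank-one update and one projection per step, achieves $O(W^3+W^2\log^2(2+MR/\ep))$.

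\paragraph{iii). A Lower Bound for Every Convex Function.}
If any randomized algorithm solves \eqref{eq:comp} with $W$ products, then $h$ satisfies $\varrho_{24W}=\Omega(R/W^{3/2})$ at every point (Theorem~\ref{thm:lower}). Thus every exploitable structure, whatever its origin, is visible in the inner radii.

\paragraph{iv). Transfer of Linear Convergence.}
Suppose that $f$ has quadratic growth and that an informed method can carry out each stage of a restart scheme with $\bar W$ products. Then our method converges linearly, with $O(\bar W^3\log(1/\ep))$ calls (Corollary~\ref{cor:linear}).

\medskip
These are statements about oracle complexity. The method attaining \eqref{eq:main} computes means of log-concave densities, and we do not analyze its arithmetic cost.

\paragraph{Organization of the Paper.}
Section~\ref{sec:warm} introduces the inner radii and the simple method. Section~\ref{sec:el} gives the sharper method. Section~\ref{sec:cube} proves the lower bound and the main theorem, and Section~\ref{sec:qg} treats quadratic growth. The appendix contains two deferred proofs.

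\subsection{Related Literature}

\paragraph{Cutting-Plane Type Algorithms.}
Our simple method is a space dilation in the sense of Shor \cite{Shor}. Rodomanov and Nesterov \cite{RN} combine subgradient and ellipsoid steps to obtain a dimension-free rate together with a rate in terms of the ambient dimension. Determinant potentials like ours are familiar from online learning \cite{CCG,HAK}. Our sharper method descends from the center-of-gravity method \cite{Levin,Newman} and the bundle-level method \cite{LNN}. The use of the mean of a log-concave posterior as a center point appears in \cite{GNT}, and the three-point inequality that we use is Csisz\'ar's \cite{Csi}. The stopping test bounds a cutting-plane model from below, as does the certificate of \cite{ZS}.

\paragraph{Matrix--Vector Lower Bounds.}
Known lower bounds for \eqref{eq:comp} concern particular functions $h$, such as quadratics \cite{BHSW,DEM} or the maximum \cite{KS}. We reduce an arbitrary $h$ to a linear system. This requires a hard system whose size is proportional to the number of products. Braverman et al.\ \cite{BHSW} obtain such systems up to logarithmic factors. We use their idea that the unexplored part of an invariant random matrix is again invariant, and we avoid the logarithms by testing rank, a problem studied in \cite{SWYZ}.

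\paragraph{Widths of Convex Sets.}
Inner radii are reciprocals of the Kolmogorov widths of a polar set. Lemma~\ref{lem:width} belongs to the family of comparisons between Kolmogorov and Bernstein widths that goes back to Mityagin and Henkin; see \cite{Ull}. We prove the version that we need.

\subsection{Notation and Assumptions}

\paragraph{Notation.}
Norms are Euclidean or spectral, and $\|x\|_H^2=x^\top Hx$. We write $B(c;R)$ for a closed ball, $\Pi_U$ for the orthogonal projector onto a subspace $U$, and $\KL$ for relative entropy. The notation $O(\cdot)$ hides universal constants only.

\paragraph{Assumptions.}
Convex functions are finite on the whole space. The known set $X\subseteq\R^d$ is closed and convex, and it is compact in Sections~\ref{sec:warm}--\ref{sec:cube}. At $x\in X$, the oracle returns $f(x)$ and an arbitrary subgradient $f'(x)$. The objective $f$ is $M$-Lipschitz on $X+B(0;\ep/M)$. No algorithm below uses $M$.

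\paragraph{Two Classical Inequalities.}
\begin{itemize}
\item \emph{Gr\"unbaum's inequality} \cite[Lemma 5.12]{LV}. Under a log-concave probability density, every closed halfspace containing the mean has probability at least $1/e$.
\item \emph{The Khatri--\v{S}id\'ak inequality} \cite{Kha,Sid}. If $\gamma$ is a centered Gaussian measure, $C$ is a symmetric closed convex set, and $C'=\{\xi:|\ip p\xi|\le1\}$, then $\gamma(C\cap C')\ge\gamma(C)\gamma(C')$.
\end{itemize}

\section{The Warm-Up: A Space-Dilation Method}\label{sec:warm}

\subsection{The Problem Setup}

\begin{definition}[Inner Radii]
For a convex function $f$, a point $z$ and $\ep>0$, let
\[
K_f(z,\ep):=\{u: f(z+u)\le f(z)+\ep\}.
\]
For an integer $r\ge0$, let $\varrho_r(f,z,\ep)$ be the largest $\varrho\in(0,\infty]$ such that $U\cap B(0;\varrho)\subseteq K_f(z,\ep)$ for some subspace $U$ of codimension at most $r$.
\end{definition}

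The maximum exists because $K_f(z,\ep)$ is closed and the set of subspaces is compact. The radii increase with $r$. For $z\in X$, they range from $\varrho_0\ge\ep/M$ to $\varrho_d=\infty$.

\begin{lemma}\label{lem:calc}
The following bounds hold.
\begin{enumerate}
\item[a)] If $f$ has the form \eqref{eq:comp}, then $\varrho_r(f,z,\ep)\ge\varrho_r(h,Az+b,\ep)$.
\item[b)] If $\phi$ is convex and $L$-smooth, then $\varrho_{r+1}(f+\phi,z,\ep)\ge\min\{\varrho_r(f,z,\ep)/2,\sqrt{\ep/L}\}$.
\item[c)] If $f$ is a maximum of $k$ convex $L$-smooth functions, then $\varrho_k(f,z,\ep)\ge\sqrt{2\ep/L}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a), take the preimage of the subspace under $A$. For b), intersect the subspace with $\nabla\phi(z)^\perp$. On the stated disc, $f$ rises by at most $\ep/2$ by convexity, and $\phi$ rises by at most $\ep/2$ by smoothness. For c), take the orthogonal complement of the $k$ gradients at $z$.
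\end{proof}

\subsection{The Algorithm and the Key Idea}

\begin{algorithm}[ht]
\caption{The Space-Dilation Method}\label{alg:sd}
\begin{algorithmic}[1]
\Require $x^0\in X$, a radius $R$ with $X\subseteq B(x^0;R)$, and a budget $N\ge1$.
\State Set $H_0=I$, $\eta=R/\sqrt N$ and $\alpha=1/\sqrt{2N}$.
\For{$t=0,\dots,N-1$}
\State Query $x^t$ and stop if $f'(x^t)=0$. Set $v_t=f'(x^t)/\|f'(x^t)\|_{H_t^{-1}}$.
\State Set $H_{t+1}=H_t+\alpha v_tv_t^\top$.
\State Let $x^{t+1}$ be the projection of $x^t-\eta H_{t+1}^{-1}v_t$ onto $X$ in the norm $\|\cdot\|_{H_{t+1}}$.
\EndFor
\State \Return the best point queried.
\end{algorithmic}
\end{algorithm}

A cut generated at a point that is not $\ep$-optimal misses the whole sublevel set, and in particular misses the disc inside it. If such a cut passes close to the minimizer, it must be nearly parallel to the disc. Its normal then lies mostly in a fixed $r$-dimensional subspace, and the metric can be dilated along that subspace only a limited number of times.

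\begin{theorem}\label{thm:sd}
Let $z$ solve \eqref{eq:prob} and write $\varrho_r=\varrho_r(f,z,\ep)$. Algorithm~\ref{alg:sd} returns an $\ep$-optimal point whenever, for some $r\ge0$,
\[
N\ge O(1)\Bigl(1+\frac{R^2}{\varrho_r^2}+r^2\log^2\Bigl(2+\frac{rR}{\varrho_0}\Bigr)\Bigr).
\]
\end{theorem}

Running the method with $N=1,2,4,\dots$ achieves this bound for the best $r$ without knowing it.

\subsection{The Detailed Convergence Proof}

\begin{proof}[Proof of Theorem~\ref{thm:sd}]
Suppose that $f(x^t)>f^*+\ep$ for all $t<N$ and that $N\ge64R^2/\varrho_r^2$. Put $V_t=\|x^t-z\|_{H_t}^2$ and $a_t=\ip{v_t}{x^t-z}$, so that $0\le a_t\le\sqrt{V_t}$. Nonexpansiveness of the projection gives
\[
V_{t+1}\le V_t+\alpha a_t^2-2\eta a_t+\eta^2 .
\]
If $V_t\le2R^2$, then $\alpha a_t\le\eta$, and hence $V_{t+1}\le V_t-\eta a_t+\eta^2$. By induction, $V_t\le R^2+t\eta^2\le 2R^2$ throughout, and $\sum_ta_t\le2R\sqrt N$. Call step $t$ \emph{close} if $a_t\le4R/\sqrt N$. At least $N/2$ steps are close.

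For $u\in K_f(z,\ep)$ we have $f(z+u)<f(x^t)$, and so $\ip{v_t}u\le a_t$. Let $U$ attain $\varrho_r$. Then
\[
\|v_t\|\le\sqrt2R/\varrho_0\ \text{ at every step},\qquad \|\Pi_Uv_t\|\le a_t/\varrho_r\le1/2\ \text{ at close steps}.
\]
Since $H_t\succeq I$, we have $\|v_t\|\ge1$. Thus $U\ne\R^d$ and $r\ge1$.

Let the columns of $E$ be an orthonormal basis of $U^\perp$, and put $G_t=E^\top H_t^{-1}E$. The Sherman--Morrison formula gives
\[
\det G_{t+1}=\Bigl(1-\frac{\alpha\theta_t}{1+\alpha}\Bigr)\det G_t,\qquad \theta_t:=v_t^\top H_t^{-1}EG_t^{-1}E^\top H_t^{-1}v_t .
\]
In the inner product defined by $H_t^{-1}$, the vector $v_t$ has unit length, and $\theta_t$ is the squared length of its projection onto $U^\perp$. At a close step, its distance from $U^\perp$ is at most $1/2$, so $\theta_t\ge3/4$. Therefore $\log\det G_N\le-3N\alpha/16\le-\sqrt N/8$.

On the other hand, $H_N\preceq(1+\sqrt{2N}R^2/\varrho_0^2)I$. With $y=\sqrt N/r$, the two bounds yield
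\[
y\le8\log\bigl(1+\sqrt{2N}R^2/\varrho_0^2\bigr)\le8\log(1+\sqrt2y)+16\log(2+rR/\varrho_0).
\]
This forces $y=O(\log(2+rR/\varrho_0))$, which fails for the stated $N$.
\end{proof}

\section{The Entropic Level Method}\label{sec:el}

We now replace $r^2\log^2$ by $r\log$ and add a stopping test.

\subsection{The Algorithm and the Convergence Guarantee}

The bundle-level method projects a point onto a polyhedron of cuts. We project a Gaussian distribution instead. Let $Y\subseteq B(c;R)$ be compact and convex, let $D\ge1$ be an integer, and set
\[
\sigma=R/\sqrt D,\qquad \gamma=\mathcal N(c,\sigma^2I).
\]
For a polyhedron $P$, call a probability measure $Q$ \emph{admissible} if $Q(P)=1$ and $\mean(Q)\in Y$. Define
\begin{equation}\label{eq:phi}
\Phi(P):=\inf\{\KL(Q\,\|\,\gamma): Q\text{ admissible}\}.
\end{equation}
Only the mean has to be feasible. For this reason, the shape of $Y$ will cost nothing.

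The method maintains the best point $\bar x$ queried so far. It also maintains the model $\psi(y)=\max_t\{f(x^t)+\ip{g_t}{y-x^t}\}$ over all past queries $x^t$, where $g_t=f'(x^t)$.

\begin{algorithm}[ht]
\caption{The Entropic Level Method, $\mathrm{EL}(Y,c,R,D,\ep,P)$}\label{alg:el}
\begin{algorithmic}[1]
\Loop
\State Let $Q$ attain $\Phi(P)$. Query $x=\mean(Q)$, and update $\bar x$ and $\psi$.
\State \textbf{if} $\min_{y\in Y}\psi(y)\ge f(\bar x)-\ep$, \Return $\bar x$ and $P$.
\State Add the constraint $\ip{f'(x)}{y-x}\le0$ to $P$.
\EndLoop
\end{algorithmic}
\end{algorithm}

Since $\psi\le f$, passing the test certifies $f(\bar x)\le\min_Yf+\ep$.

\begin{theorem}\label{thm:el}
Let $X\subseteq B(c;R)$, let $z$ solve \eqref{eq:prob}, and write $\varrho_r=\varrho_r(f,z,\ep)$. If
\[
D\ge\max\{256R^2/\varrho_r^2,\ r\log(3+6R/\varrho_0)\}
\]
for some $r\ge0$, then $\mathrm{EL}(X,c,R,D,\ep,\R^d)$ stops within $4D$ oracle calls.
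\end{theorem}

We call the following scheme the \emph{universal method}. For $D=1,2,4,\dots$, run Algorithm~\ref{alg:el} from scratch for at most $4D$ calls, and stop as soon as a test is passed. By Theorem~\ref{thm:el}, its total number of calls is
\begin{equation}\label{eq:univ}
O(1)\min_{r\ge0}\Bigl\{1+\frac{R^2}{\varrho_r^2}+r\log\Bigl(2+\frac{MR}{\ep}\Bigr)\Bigr\}.
\end{equation}
The choices $r=0$ and $r=d$ recover the classical bounds of the subgradient method and of the center-of-gravity method.

\subsection{The Detailed Convergence Analysis}

The first lemma shows that each cut raises $\Phi$ by a constant.

\begin{lemma}\label{lem:progress}
Suppose that $Y$ meets the interior of $P$. Then $\Phi(P)$ is attained by a unique $Q$. If $H$ is a closed halfspace whose boundary contains $\mean(Q)$, then $\Phi(P\cap H)\ge\Phi(P)+0.458$.
\end{lemma}
\begin{proof}
Let $\Lambda(y)=\log\int_Pe^{\ip yx}\,d\gamma(x)$, and consider the convex function $\Lambda(y)-\min_{x\in Y}\ip yx$. Choose $x_0\in Y$ and $\delta>0$ with $B(x_0;\delta)\subseteq P$. Integrating only over $B(x_0+\frac{3\delta y}{4\|y\|};\frac\delta4)$ shows that this function is at least $\delta\|y\|/2$ minus a constant. It therefore has a minimizer $y$, and optimality says that $\nabla\Lambda(y)$ minimizes $\ip y\cdot$ over $Y$.

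Let $Q$ have density $e^{\ip yx-\Lambda(y)}\mathbf 1_P(x)$ with respect to $\gamma$. It is log-concave and admissible, with mean $\nabla\Lambda(y)$. Every admissible $Q'$ satisfies the three-point inequality
\[
\KL(Q'\|\gamma)=\KL(Q'\|Q)+\ip y{\mean(Q')}-\Lambda(y)\ge\KL(Q'\|Q)+\KL(Q\|\gamma).
\]
Hence $Q$ is the unique minimizer. If also $Q'(H)=1$, then $\KL(Q'\|Q)\ge-\log Q(H)$. By Gr\"unbaum's inequality, this is at least $-\log(1-1/e)>0.458$.
\end{proof}

The second lemma bounds $\Phi$ from above by exhibiting an admissible measure.

\begin{lemma}\label{lem:compare}
Let $x'\in Y$, $\varrho_0>0$ and $P=\{y:\ip{p_t}{y-x'}\le1\ \forall t\}$, where $\|p_t\|\le2/\varrho_0$. Let $U$ have codimension at most $r\le D$. Let $C\subseteq U$ be a symmetric closed set on which $|\ip{p_t}\xi|\le1/2$ for all $t$. If $C$ has probability at least $e^{-\beta}$ under $\mathcal N(0,\sigma^2\Pi_U)$, then
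\[
\Phi(P)\le D/2+r\log(3+6R/\varrho_0)+\beta .
\]
\end{lemma}
\begin{proof}
Let $\xi\sim\mathcal N(0,\sigma^2I)$, and let $\mathcal E$ be the event that $\Pi_U\xi\in C$ and $\|\Pi_{U^\perp}\xi\|\le\varrho_0/4$. On $\mathcal E$ we have $x'+\xi\in P$. Let $Q'$ be the law of $x'+\xi$ given $\mathcal E$. By symmetry its mean is $x'$, so it is admissible, and
\[
\KL(Q'\|\gamma)=\frac{\|x'-c\|^2}{2\sigma^2}-\log\Pr(\mathcal E)\le\frac D2-\log\Pr(\mathcal E).
\]
The two conditions defining $\mathcal E$ are independent. The second holds if each coordinate of $\xi$ in $U^\perp$ is at most $\varrho_0/(4\sqrt r)$ in absolute value. As $\sigma\sqrt r\le R$, each coordinate does so with probability at least $\frac23\min\{1,\varrho_0/(4R)\}\ge(3+6R/\varrho_0)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:el}]
Suppose that the first $N\ge1$ tests fail. The last failure provides $\hat x\in X$ with $\psi(\hat x)<f(\bar x)-\ep$. Since $f(x^t)\ge f(\bar x)$, this gives
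\[
\ip{g_t}{\hat x-x^t}<-\ep\qquad\text{for all }t.
\]
In particular, $\hat x$ is interior to $P$. Thus every step is well defined, and Lemma~\ref{lem:progress} gives $\Phi(P)\ge0.458N$.

Let $x'=(\hat x+z)/2$. For $u\in K_f(z,\ep)$, convexity gives $\ip{g_t}{z+u-x^t}\le f(z+u)-f(x^t)\le\ep$. Averaging the two inequalities shows that $x'+u/2$ satisfies every constraint strictly. Put $p_t=g_t/\ip{g_t}{x^t-x'}$. Then
\[
P=\{y:\ip{p_t}{y-x'}\le1\ \forall t\},\qquad \ip{p_t}u\le2\quad\text{for all }u\in K_f(z,\ep).
\]
Hence $\|p_t\|\le2/\varrho_0$, and $\|\Pi_Up_t\|\le2/\varrho_r$ for a subspace $U$ attaining $\varrho_r$.

Let $\xi\sim\mathcal N(0,\sigma^2\Pi_U)$. Since $\sigma\le\varrho_r/16$, the variable $\ip{p_t}\xi$ has standard deviation at most $1/8$. By Chebyshev's inequality, $|\ip{p_t}\xi|\le1/2$ with probability at least $15/16$. By the Khatri--\v{S}id\'ak inequality, all $N$ events hold together with probability at least $e^{-0.065N}$. Lemma~\ref{lem:compare} now gives $0.458N\le1.5D+0.065N$, and so $N<4D$.
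\end{proof}

\section{Comparison with Fully Informed Methods}\label{sec:cube}

\subsection{The Problem Setup}

In this section $0\in X\subseteq B(0;R)\subseteq\R^d$, and $h:\R^n\to\R$ is an arbitrary convex function.

\begin{definition}[Informed Complexity]
An \emph{informed algorithm} knows $h$, $b$, $X$ and $\ep$. It accesses $A\in\R^{n\times d}$ through adaptively chosen products $Av$ and $A^\top w$, and it may use randomness and unlimited computation. We let $W(h,X,\ep)$ be the least integer $W\ge1$ with the following property. For every $b$, some informed algorithm using at most $W$ products returns, for every $A$ with $\|A\|\le1$ and with probability at least $2/3$, a point $\hat x\in\R^d$ with
\[
h(A\hat x+b)\le\min_{x\in X}h(Ax+b)+\ep .
\]
\end{definition}

An informed algorithm may use the conjugate of $h$, its proximal map, its pieces, or anything else about it, for free. Its output need not even be feasible. Reading $A$ shows that $W\le\min\{n,d\}$.

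\subsection{The Main Results}

\begin{theorem}[Informed Efficiency Forces Large Discs]\label{thm:lower}
Let $W=W(h,X,\ep)$. Suppose that the orthogonal projection of $X$ onto some $12W$-dimensional subspace contains the centered ball of radius $R'>0$ in that subspace. Then
\[
\varrho_{24W}(h,z,\ep)\ge\frac{R'}{2400\,(6W)^{3/2}}\qquad\text{for every }z\in\R^n .
\]
\end{theorem}

\begin{theorem}[The Price of Unknown Structure]\label{thm:main}
Let $f(x)=h(Ax+b)$ with $\|A\|\le1$. Put $W=W(h,X,\ep)$ and $\ell=\log(2+MR/\ep)$.
\begin{enumerate}
\item[a)] If $X=B(0;R)$, the universal method finds and certifies an $\ep$-optimal point of $X$ with $O(W^3+W\ell)$ oracle calls.
\item[b)] For every compact convex $X$, a deterministic method that depends only on $X$ and $\ep$ does so with $O(N\log(2N))$ calls, where $N=W^4+W\ell$.
\end{enumerate}
\end{theorem}

We make three remarks.

First, the proof of part a) applies equally to Algorithm~\ref{alg:sd}. That method finds an $\ep$-optimal point within $O(W^3+W^2\ell^2)$ calls, so the cubic law does not depend on high-dimensional integration.

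Second, the theorem also compares the universal method with black-box methods designed for a particular class.

\begin{corollary}\label{cor:class}
Let $\mathcal F$ be any class of convex functions that is closed under the substitutions $h\mapsto h(A\cdot+b)$ with $\|A\|\le1$. Suppose that some randomized first-order method minimizes the members of $\mathcal F$ over $B(0;R)$ to accuracy $\ep$ with $T\ge1$ calls and success probability $2/3$. Then the universal method needs $O(T^3+T\ell)$ calls on each $f\in\mathcal F$.
\end{corollary}
\begin{proof}
Take $h=f$. Two products give a value and a subgradient of $h(A\cdot+b)$, so $W\le2T$. Apply Theorem~\ref{thm:main}a) with $A=I$ and $b=0$.
\end{proof}

Such classes include H\"older smooth functions, functions on the whole space with $k$ smooth pieces, functions of a few linear forms, and maximum eigenvalues of affine matrix maps of a given size.

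Third, the bound in part a) cannot be improved by more than logarithmic factors. The next proposition is proved in the appendix.

\begin{proposition}[Tightness]\label{prop:tight}
\leavevmode
\begin{enumerate}
\item[a)] Let $h(u)=\max_{i\le n}u_i$, let $X$ be the unit ball of $\R^{2n}$, and let $\ep=1/(2\sqrt n)$. Then $W\le n^{1/3}\,\mathrm{polylog}(n)$, while every deterministic black-box method needs at least $n$ calls on some function $h(Ax)$ with $\|A\|\le1$.
\item[b)] Every convex $h$ on $\R^n$ has $W\le n$. For small $\ep$, a deterministic black-box method that minimizes all $1$-Lipschitz convex functions over the unit ball of $\R^n$ needs $\Omega(n\log(1/\ep))$ calls.
\end{enumerate}
\end{proposition}

\subsection{The Detailed Proofs}

The idea of the lower bound is as follows. If a sublevel set contains no large disc of small codimension, then it has a section of comparable dimension that is small in \emph{every} direction. When $A$ maps into that section, minimizing $h(Ax+b)$ requires solving a linear system accurately, and knowing $h$ does not help.

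The Kolmogorov width of a compact set $G$ is
\[
w_r(G):=\min_{\dim E\le r}\ \max_{p\in G}\ \dist(p,E),
\]
where $E$ ranges over linear subspaces.

\begin{lemma}\label{lem:width}
If $w_{4m}(G)\ge w>0$, then there is an $m$-dimensional subspace $F$ such that
\[
\max_{p\in G}\ip pu\ge\frac{w}{4\sqrt m}\|u\|\qquad\text{for all }u\in F.
\]
\end{lemma}
\begin{proof}
Choose $p_1,\dots,p_{4m}\in G$ that span a parallelepiped of maximal volume. This volume is positive. By maximality, $p_i$ is a point of $G$ farthest from the span of the others, so its distance from that span is at least $w$.

Let $\Gamma$ have rows $p_i^\top$. The diagonal entries of $(\Gamma\Gamma^\top)^{-1}$ are the inverse squares of these distances, so its trace is at most $4m/w^2$. Hence at most $m$ of the $4m$ singular values of $\Gamma$ are below $w/2$. Thus $\|\Gamma u\|\ge w\|u\|/2$ on a subspace of dimension $3m$.

Within this subspace, impose the $2m$ equations $\ip{p_{2i-1}+p_{2i}}u=0$, and take an $m$-dimensional subspace $F$ of solutions. For $u\in F$, the entries of $\Gamma u$ come in opposite pairs. Therefore $\max_i\ip{p_i}u=\|\Gamma u\|_\infty\ge\|\Gamma u\|/\sqrt{4m}$.
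\end{proof}

The next lemma is proved in the appendix.

\begin{lemma}\label{lem:system}
Let $m\ge3$, $R'>0$ and $\delta=R'/(30\sqrt m)$. Call $Z\in\R^{m\times2m}$ \emph{solvable} if $\|Z\|\le1$ and $Zy=\delta e_1$ for some $y$ with $\|y\|\le R'$. No randomized algorithm using at most $m/3-1$ products with $Z$ and $Z^\top$ returns, for every solvable $Z$ and with probability at least $2/3$, a vector $\hat y$ with
\[
\|Z\hat y-\delta e_1\|\le R'/(600m).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Put $m=6W$, $\varrho=R'/(2400m^{3/2})$ and $K=K_h(z,\ep)$. Suppose that $\varrho_{4m}(h,z,\ep)<\varrho$.

The set $K$ is a closed convex neighborhood of $0$. Its polar $G=\{p:\ip pu\le1\ \forall u\in K\}$ is therefore compact, and $K$ is the polar of $G$. If $G$ were within distance $1/\varrho$ of a subspace $E$ with $\dim E\le4m$, then $K$ would contain $E^\perp\cap B(0;\varrho)$. Hence $w_{4m}(G)\ge1/\varrho$. Lemma~\ref{lem:width} gives an $m$-dimensional subspace $F$ with
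\begin{equation}\label{eq:section}
\|u\|\le4\sqrt m\,\varrho=R'/(600m)\qquad\text{for all }u\in K\cap F.
\end{equation}

Let $J:\R^m\to\R^n$ be an isometry onto $F$. Let $J':\R^{2m}\to\R^d$ be an isometry onto the subspace in the hypothesis. For a solvable $Z$, define
\[
A=JZJ'^\top,\qquad b=z-\delta Je_1,\qquad\text{so that}\qquad Ax+b=z+J(ZJ'^\top x-\delta e_1).
\]
Then $\|A\|\le1$, and $b$ does not depend on $Z$. A product with $A$ or $A^\top$ costs one product with $Z$ or $Z^\top$.

A solution $y$ of norm at most $R'$ equals $J'^\top x$ for some $x\in X$. Thus $\min_{x\in X}h(Ax+b)\le h(z)$. With probability at least $2/3$, the informed algorithm therefore returns $\hat x$ with $J(ZJ'^\top\hat x-\delta e_1)\in K\cap F$. By \eqref{eq:section}, the vector $\hat y=J'^\top\hat x$ has residual at most $R'/(600m)$. Since $W\le m/3-1$, this contradicts Lemma~\ref{lem:system}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
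All radii of objectives below are taken at a minimizer and at level $\ep$.

\emph{Part a).} If $d\le24W$, use \eqref{eq:univ} with $r=d$. Otherwise, Theorem~\ref{thm:lower} applies with $R'=R$. Together with Lemma~\ref{lem:calc}a), it gives $R^2/\varrho_{24W}(f)^2=O(W^3)$. Use \eqref{eq:univ} with $r=24W$.

\emph{Part b).} For an integer $j\ge1$, let $w=w_j(X)\le R$ and let $E$ attain this width. We define an equivalent \emph{problem $j$}. If $w=0$, it is \eqref{eq:prob} restricted to $E$. If $w>0$, it is the minimization of $f\circ T$ over $T^{-1}X$, where
\[
T=(R/w)\Pi_E+\Pi_{E^\perp},\qquad T^{-1}X\subseteq B(0;\sqrt2w).
\]
For $D=1,2,4,\dots$ and $j=1,2,4,\dots,D$, the method runs Algorithm~\ref{alg:el} on problem $j$ for at most $4D$ calls. It stops at the first passed test. It suffices to show that some run with $D=O(N)$ succeeds.

Let $j$ be the power of two in $[48W,96W)$. If $w=0$, apply Theorem~\ref{thm:el} with $r=j$. Otherwise $w_{48W}(X)\ge w>0$, and we apply Lemma~\ref{lem:width} to $X$ with $m=12W$. Comparing support functions shows that a $12W$-dimensional projection of $X$ contains the centered ball of radius $R'=w/(4\sqrt{12W})$. Theorem~\ref{thm:lower} and Lemma~\ref{lem:calc}a) give $w/\varrho_{24W}(f)=O(W^2)$.

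Since $T$ is the identity on $E^\perp$ and $\|T\|\le R/w$,
\[
\varrho_{24W+j}(f\circ T)\ge\varrho_{24W}(f),\qquad \varrho_0(f\circ T)\ge\frac{w\ep}{RM}.
\]
Apply Theorem~\ref{thm:el} with radius $\sqrt2w$ and $r=24W+j$. It shows that some $D=O(W^4+W\ell)$ suffices.
\end{proof}

\section{Linear Convergence under Quadratic Growth}\label{sec:qg}

We now assume that the solution set $X^*$ is nonempty and that, for a known $\mu>0$,
\begin{equation}\label{eq:qg}
f(x)-f^*\ge\frac\mu2\dist^2(x,X^*)\qquad\text{for all }x\in X.
\end{equation}
Combining this with $f(x^0)-f^*\le\|f'(x^0)\|\dist(x^0,X^*)$ bounds the initial gap by $\Delta_0:=2\|f'(x^0)\|^2/\mu$, as in \cite{ZS}. We assume $\Delta_0>\ep$, since otherwise $x^0$ is already $\ep$-optimal.

\subsection{The Algorithm and the Convergence Guarantee}

Restarting from scratch would pay the logarithm in \eqref{eq:univ} in every stage, which gives $\log^2(1/\ep)$ in total. Algorithm~\ref{alg:qg} instead keeps its cuts and relaxes them slightly. The potential $\Phi$ then carries over between stages, and the logarithm is paid once.

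\begin{algorithm}[ht]
\caption{The Entropic Level Method under Quadratic Growth}\label{alg:qg}
\begin{algorithmic}[1]
\Require $x^0\in X$, $\mu$, $\ep$ and an integer $D\ge1$.
\State Query $x^0$. Set $\bar x=x^0$, $P=\R^d$ and $S=\lceil\log_4(\Delta_0/\ep)\rceil$.
\For{$s=0,\dots,S-1$}
\State Set $\ep_s=4^{-s-1}\Delta_0$, $R_s=\sqrt{32\ep_s/\mu}$, $c_s=\bar x$ and $Y_s=X\cap B(c_s;R_s)$.
\State Set $(\bar x,P)\gets\mathrm{EL}(Y_s,c_s,R_s,D,\ep_s,P)$, keeping $\bar x$ and $\psi$ from earlier stages.
\State Relax each constraint added in this stage to $\ip{g_t}{y-x^t}\le\ep_s$.
\EndFor
\State \Return $\bar x$.
\end{algorithmic}
\end{algorithm}

If $f(c_s)-f^*\le4\ep_s$, then \eqref{eq:qg} provides $z_s\in X^*$ with $\|z_s-c_s\|\le R_s/2$. The test ending stage $s$ then certifies a gap of at most $\ep_s=4\ep_{s+1}$. By induction, any output is $\ep$-optimal, whatever $D$ is. We run the algorithm with $D=1,2,4,\dots$ and abort each run after $15SD$ calls.

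\begin{theorem}\label{thm:qg}
Suppose that \eqref{eq:qg} holds and that, for some $r\ge1$ and $L>0$,
\[
\varrho_r(f,z,\Delta)\ge\sqrt{\Delta/L}\qquad\text{for all }z\in X^*\text{ and }\Delta\in[\ep/4,\Delta_0].
\]
Without knowing $r$ or $L$, the scheme returns an $\ep$-optimal point after at most
\[
O(1)\Bigl(r\log(2r)+\frac L\mu\Bigr)\log\Bigl(2+\frac{M^2}{\mu\ep}\Bigr)
\]
oracle calls.
\end{theorem}

\begin{corollary}[Transfer of Linear Convergence]\label{cor:linear}
Let $f(x)=h(Ax+b)+\phi(x)$ satisfy \eqref{eq:qg}, where $h$ is convex, $\|A\|\le1$, and $\phi$ is convex and $L_\phi$-smooth. Suppose that
\[
W\bigl(h,B(0;\sqrt{\Delta/\mu}),\Delta\bigr)\le\bar W\qquad\text{for all }\Delta\in[\ep/4,\Delta_0].
\]
Then the scheme needs $O\bigl((\bar W^3+L_\phi/\mu)\log(2+M^2/(\mu\ep))\bigr)$ oracle calls.
\end{corollary}
\begin{proof}
If $d\le24\bar W$, apply Theorem~\ref{thm:qg} with $r=d$ and $L=\mu$. Otherwise, Theorem~\ref{thm:lower} and Lemma~\ref{lem:calc}a) and b) verify its hypothesis with $r=24\bar W+1$ and $L=O(\mu\bar W^3+L_\phi)$.
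\end{proof}

Two comments follow. First, a restart scheme halves the distance to $X^*$ by reaching accuracy $\mu R^2/8$ on a ball of radius $R$. The corollary asks the informed method only for accuracy $\mu R^2$. It therefore applies whenever an informed restart scheme has bounded cost per stage.

Second, for a maximum of $k$ convex $L$-smooth functions, Lemma~\ref{lem:calc}c) gives the factor $k\log(2k)+L/\mu$ in front of the logarithm. This is below the factor $k\sqrt{L/\mu}$ of \cite{LZ1} when $\log^2k\ll L/\mu\ll k^2$. The methods of \cite{ZS,LZ1} have cheaper iterations, and they allow $f$ to be defined on $X$ only.

\subsection{The Convergence Analysis}

Put $J=\lceil\log_2\sqrt r\rceil$ and $r'=r(J+1)+1$, and assume $D\ge\max\{r',2^{15}L/\mu\}$. Write $\Phi_s$ and $\gamma_s$ for the objects in \eqref{eq:phi} during stage $s$.

Fix a stage $s$ and any polyhedron $P$ occurring in it before the relaxation. Let $a_t\ge0$ be the \emph{age} of constraint $t$, meaning that it was added in stage $s-a_t$. Abbreviate $z=z_s$, $\sigma=R_s/\sqrt D$ and $\varrho=\sqrt{\ep_s/L}$. The assumption on $D$ gives $\sigma\le\varrho/32$.

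\begin{lemma}\label{lem:slack}
There are $x'\in X\cap B(c_s;3R_s/4)$ and vectors $p_t$ such that
\begin{enumerate}
\item[a)] $P=\{y:\ip{p_t}{y-x'}\le1\ \forall t\}$;
\item[b)] $\ip{p_t}u\le2$ for all $u\in K_f(z,\ep_{s-a_t})$;
\item[c)] every $y$ in the relaxed polyhedron satisfies $\ip{p_t}{y-x'}\le3$ for all $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $P$ has a constraint of age $0$, the latest failed test provides $\hat x\in Y_s$ with $\ip{g_t}{\hat x-x^t}<-\ep_s$ for all $t$. Otherwise take $\hat x=z$, for which $\ip{g_t}{\hat x-x^t}\le0$. Let $x'=(\hat x+z)/2$, which lies in $X\cap B(c_s;3R_s/4)$.

The slack $m_t$ of constraint $t$ at $x'$ is at least $\ep_s/2$ if $a_t=0$, and at least $\ep_{s-a_t}$ otherwise. Setting $p_t=g_t/m_t$ gives a). The relaxation adds $\ep_s\le2m_t$ to the slacks of age $0$, which gives c).

For $u\in K_f(z,\ep_{s-a_t})$, convexity gives $\ip{g_t}{z+u-x^t}\le\ep_{s-a_t}$. Averaging with the inequality for $\hat x$ shows that $x'+u/2$ satisfies constraint $t$. This is b).
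\end{proof}

In particular, $Y_s$ always meets the interior of $P$, so Lemma~\ref{lem:progress} applies at every step. Next we show that the cost of a constraint decays geometrically with its age. Define
\[
\beta:=0.7+0.065\sum_t4^{-a_t}.
\]

\begin{lemma}\label{lem:age}
For every vector $v$, there are a subspace $U\perp v$ of codimension at most $r'$ and a symmetric closed convex set $C\subseteq U$ with the following properties. On $C$, we have $|\ip{p_t}\xi|\le1/2$ for all $t$. For every $\tau\in(0,\sigma]$, the set $C$ has probability at least $e^{-\beta}$ under $\mathcal N(0,\tau^2\Pi_U)$.
\end{lemma}
\begin{proof}
For $0\le i\le s$, let $U_i$ attain $\varrho_r(f,z,\ep_{s-i})\ge2^i\varrho$. Put $V_i=v^\perp\cap U_0\cap\dots\cap U_{\min\{i,s\}}$ and $U=V_J$. The sets $K_f(z,\cdot)$ are nested, so Lemma~\ref{lem:slack}b) gives
\begin{equation}\label{eq:decay}
\|\Pi_{V_i}p_t\|\le2^{1-\min\{i,a_t\}}/\varrho\qquad\text{for all }i\ge0 .
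\end{equation}
Each difference $\Pi_{V_i}-\Pi_{V_{i+1}}$ is a projector of rank at most $r$. Define the seminorm
\[
\Theta(\xi)=\sum_{i\ge J}\frac{2^{1-i}}\varrho\,\|(\Pi_{V_i}-\Pi_{V_{i+1}})\xi\|,
\]
and let $\tilde p_t$ be the projection of $p_t$ onto $V_{\max\{a_t,J\}}$. Telescoping from $V_J$ to $V_{\max\{a_t,J\}}$ and using \eqref{eq:decay} gives $|\ip{p_t}\xi|\le|\ip{\tilde p_t}\xi|+\Theta(\xi)$ for $\xi\in U$. We therefore take
\[
C=\{\xi\in U:\ \Theta(\xi)\le1/4,\ \ |\ip{\tilde p_t}\xi|\le1/4\ \ \forall t\}.
\]

Let $\xi\sim\mathcal N(0,\tau^2\Pi_U)$. Then $\mathbb E\,\Theta(\xi)\le2^{2-J}\sqrt r\,\sigma/\varrho\le1/8$, so $\Theta(\xi)\le1/4$ with probability at least $1/2\ge e^{-0.7}$. By \eqref{eq:decay}, $\ip{\tilde p_t}\xi$ has standard deviation at most $2^{-a_t}/16$. By Chebyshev's inequality, its condition holds with probability at least $1-4^{-a_t}/16\ge\exp(-0.065\cdot4^{-a_t})$. The Khatri--\v{S}id\'ak inequality lets us multiply these probabilities.
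\end{proof}

\begin{lemma}[The Potential Carries Over]\label{lem:carry}
Let $P$ be the final polyhedron of a stage $s<S-1$, and let $P^+$ be its relaxation. Then
\[
\Phi_s(P)\le\Phi_{s+1}(P^+)+0.51D+2.5r'+\beta .
\]
\end{lemma}
\begin{proof}
The point $c_{s+1}$ is either $c_s$ or a query of stage $s$, so it lies in $Y_s$. Put $\bar c=\frac56x'+\frac16c_{s+1}\in Y_s$. Apply Lemma~\ref{lem:age} with $v=\bar c-c_s$ and $\tau^2=\frac{143}{144}\sigma^2$.

Let $\zeta$ be drawn from the measure attaining $\Phi_{s+1}(P^+)$. Independently, let $\xi$ be drawn from $\mathcal N(0,\tau^2\Pi_U)$ conditioned on $C$. Let $Q'$ be the law of
\begin{equation}\label{eq:mix}
x'+\tfrac16(\zeta-x')+\xi .
\end{equation}
This point lies in $P$ by Lemma~\ref{lem:slack}c), because $\frac36+\frac12=1$. Its mean is $\frac56x'+\frac16\mathbb E\zeta\in X$. Since $\|\mathbb E\zeta-c_s\|\le R_s+R_{s+1}=\frac32R_s$, the mean is within $(\frac58+\frac14)R_s$ of $c_s$. Thus $Q'$ is admissible in stage $s$.

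Let $\nu$ be the law of \eqref{eq:mix} when instead $\zeta\sim\gamma_{s+1}=\mathcal N(c_{s+1},\frac14\sigma^2I)$ and $\xi$ is not conditioned. The data-processing inequality gives
\[
\KL(Q'\|\nu)\le\Phi_{s+1}(P^+)+\beta .
\]
The measure $\nu$ is Gaussian with mean $\bar c$, variance $\sigma^2$ on $U$, and variance $\sigma^2/144$ on $U^\perp$. As $\bar c-c_s\perp U$, its factor on $U$ coincides with that of $\gamma_s$. Maximizing the ratio of the densities on $U^\perp$ gives
\[
\log\frac{d\nu}{d\gamma_s}\le r'\log12+\frac{\|\bar c-c_s\|^2}{2\tau^2}\le2.5r'+0.51D .
\]
Adding the last two displays bounds $\KL(Q'\|\gamma_s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qg}]
Put $\ell=\log(3+96M^2/(\mu\ep))$, and assume in addition that $D\ge r'\ell/S$. Consider any moment of the run, and let $N$ be the number of constraints added so far. By Lemma~\ref{lem:progress}, the potential has risen by at least $0.458N$ within stages, starting from a nonnegative value. Lemma~\ref{lem:carry} bounds its drop between stages.

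We also bound its current value. We have $R_s\le4M/\mu$ and $\varrho_0(f,z_s,\ep_s)\ge\ep/(4M)$. Lemmas~\ref{lem:compare}, \ref{lem:slack} and \ref{lem:age} therefore give $\Phi_s(P)\le D/2+r'\ell+\beta$.

These bounds involve one term $\beta$ per stage, and each constraint enters them at most once with each age. The terms thus sum to at most $0.7S+\frac43\cdot0.065N$. Consequently,
\[
0.458N\le S(0.51D+2.5r'+0.7)+r'\ell+0.087N\le4.71SD+0.087N ,
\]
and $N\le13SD$. Every call adds a constraint, except for the initial call and the last call of each stage. The run therefore finishes within $15SD$ calls.

Doubling reaches a sufficient $D$ at a total cost of $O(S(r'+L/\mu)+r'\ell)$ calls. Since $S=O(\ell)$ and $r'=O(r\log(2r))$, the theorem follows.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:system}]
Let $\Pi$ be a uniformly random orthogonal projector on $\R^{2m}$ of rank $k\in\{m,m-1\}$. Let $Z$ consist of its first $m$ rows. Then $\|Z\|\le1$, and a product with $Z$ or $Z^\top$ costs one product with $\Pi$.

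Suppose that the algorithm exists. Use one more product to compute its residual, and \emph{accept} if the residual is at most $R'/(600m)$. We show that this test separates the two ranks better than any test with $T=\lfloor m/3\rfloor$ products can.

If $v$ is uniform on the unit sphere of $\R^j$ with $j\ge3$, the density of $v_1$ is at most $\sqrt{j/(2\pi)}$. Hence $|v_1|>1/(20\sqrt j)$ with probability at least $0.95$.

\emph{Rank $m$.} The range of $\Pi$ almost surely meets the $(m+1)$-dimensional subspace $\{y:y_2=\dots=y_m=0\}$ in a line. By invariance, this line is uniformly distributed in that subspace. If $v$ is a unit vector on it, then $y=\delta v/v_1$ solves $Zy=\delta e_1$. With probability at least $0.95$, we have $\|y\|\le20\delta\sqrt{m+1}\le R'$. The test therefore accepts with probability at least $0.95\cdot\frac23>0.63$.

\emph{Rank $m-1$.} The kernel of $\Pi$ almost surely meets $\R^m\times\{0\}$ in a uniformly distributed line. Let $(v,0)$ be a unit vector on it. Then $Z^\top v=0$, so every residual is at least $\delta|v_1|$. This exceeds $R'/(600m)$ with probability at least $0.95$. The test accepts with probability at most $0.05$.

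\emph{The two ranks are hard to distinguish.} Fix the random seed of the test. The span $V_t$ of the first $t$ queries and answers is invariant under $\Pi$, and $\Pi$ is known on it. We may thus assume that the next query is a unit vector $v\perp V_t$.

We claim that $\dim V_t=2t$ almost surely and that, given the history, the restriction of $\Pi$ to $V_t^\perp$ is a uniformly random projector of rank $k-t$. Assuming this for some $t<T$, we have
\[
\Pi v=\lambda v+\sqrt{\lambda(1-\lambda)}\,w,\qquad \lambda\sim\mathrm{Beta}\Bigl(\frac{k-t}2,\frac{2m-k-t}2\Bigr).
\]
Here $w$ is a uniform unit vector orthogonal to $V_t$ and $v$, independent of $\lambda$. The plane spanned by $v$ and $w$ is invariant, and $\Pi$ has rank one on it. Given $(\lambda,w)$, the law of $\Pi$ is invariant under all orthogonal maps that fix $V_{t+1}$ pointwise. This proves the claim for $t+1$.

Only the law of $\lambda$ depends on $k$. With $a=(m-t)/2$, it is $\mathrm{Beta}(a,a)$ for $k=m$ and $\mathrm{Beta}(a-\frac12,a+\frac12)$ for $k=m-1$. Under the first law, $\log(\lambda/(1-\lambda))$ has mean zero. The relative entropy of the first law with respect to the second is therefore
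\[
\log\frac{\Gamma(a-\frac12)\Gamma(a+\frac12)}{\Gamma(a)^2}\le\log\frac a{a-\frac12}=\log\frac{m-t}{m-t-1},
\]
where we used $\Gamma(a+\frac12)^2\le\Gamma(a)\Gamma(a+1)$. By the chain rule, the two transcripts have relative entropy at most $\log\frac m{m-T}\le\log\frac32$. By Pinsker's inequality, their total variation distance is below $0.46$. This contradicts the gap of $0.58$ between the acceptance probabilities.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
In part b), the $n$ products $A^\top e_i$ reveal $A$, and the lower bound is classical \cite{NY}. We prove part a).

\emph{The black-box bound.} We recall the resisting oracle of \cite{NY}. Suppose that a method makes $n-1$ queries $x^1,\dots,x^{n-1}$ and outputs $x^n$. After seeing $x^t$, choose a unit vector $v_t\in\R^{2n}$ orthogonal to $x^1,\dots,x^t$ and to $v_1,\dots,v_{t-1}$. Answer according to $\max_{i\le t}\ip{v_i}x$. All answers are valid for $f(x)=\max_{i\le n}\ip{v_i}x$. For this function, $f(x^n)\ge0$ and $f^*=-1/\sqrt n<-\ep$.

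\emph{The informed bound.} We use the following result \cite[Theorem 1.2]{KOS}. If the rows of a matrix $G$ have norm at most $1$, then $\max_i(Gy)_i$ can be minimized over the unit ball to accuracy $\ep$ by a deterministic algorithm with $\ep^{-2/3}$ products, up to factors polylogarithmic in $1/\ep$ and the dimensions. It remains to absorb the offset $b$.

Shift $b$ so that $\max_ib_i=0$, and raise all entries below $-2$ to $-2$. The latter change does not affect $f(x)=\max_i(Ax+b)_i$ on the unit ball, and it can only increase $f$ elsewhere. Now $f^*\in[-1,1]$.

For $v\in[-1,2]$, form $G$ with rows $(A_i,\,b_i-v)$ and one more row $(0,-1)$. These rows have norm at most $5$. Rescale, and apply the cited result to minimize $\max_i(Gy)_i$ to accuracy $\ep/4$. If the output $y=(x,t)$ makes all entries of $Gy$ negative, then $t>0$ and $f(x/t)<v$. This happens whenever $v\ge f^*+\ep/2$, because $(x^*,1)/\sqrt2$ then makes all entries at most $-\ep/(2\sqrt2)$, where $x^*$ is a minimizer.

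Bisection on $v$ thus finds a point of value at most $f^*+\ep$ in $O(\log(2/\ep))$ trials. Since $\ep^{-2/3}=O(n^{1/3})$, the bound on $W$ follows.
\end{proof}

\end{document}
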